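\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\oo}{\mathfrak o}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Purity for homogeneous spaces and principal bundles over ramified regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Panin proved purity for the functor $S\mapsto C(S)/\mu(G(S))$, where $C$ is a torus, over semi-local rings of smooth varieties. We replace the torus by an arbitrary quotient $G/H$ of reductive group schemes, and the ground field by an arbitrary excellent regular ring of dimension at most three. Ramification in mixed characteristic is allowed. The main step is a proof, for all reductive group schemes over the resulting rings, of the purity conjecture of Colliot-Th\'el\`ene and Sansuc. In particular, that conjecture holds for all excellent regular local rings of dimension three.
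\end{abstract}

\section{Main results}

Reductive group schemes are always smooth and affine, with connected geometric fibres. Let $R$ be a regular semi-local domain with fraction field $K$, and let $\mathcal F$ be a functor on $R$-algebras. An element of $\mathcal F(K)$ is \emph{unramified} if it comes from $\mathcal F(R_{\mathfrak p})$ for each prime $\mathfrak p$ of height one. \emph{Purity} means that all unramified elements come from $\mathcal F(R)$.

Theorem A of \cite{Pa1} establishes purity for $S\mapsto C(S)/\mu(G(S))$. There $\mu:G\to C$ is a smooth homomorphism, with reductive kernel, from a reductive group scheme to a torus, and $R$ is a semi-local ring of a smooth variety. A conjecture going back to Colliot-Th\'el\`ene and Sansuc \cite{CTS}, \cite[Conj.~3.2.1]{Ce} predicts purity for the non-abelian functor $H^1(-,G)$. We work under the following hypothesis.
\begin{itemize}
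\item[$(*)$] \emph{$R$ is a regular semi-local domain which is flat, with geometrically regular fibres, over an excellent regular ring $B$ with $\dim B\le3$.}
\end{itemize}
The dimension and the residue fields of $R$ are arbitrary. Regular local rings that contain a field, or are unramified, satisfy $(*)$. So do all excellent regular semi-local domains of dimension three, and all the ramified rings
\[
\mathbb Z_p[[x,y,z,t_1,\dots,t_d]]/(p-f(x,y,z)),\qquad f\in(x,y,z)^2 .
\]

\begin{thm}\label{A}
Let $R$ satisfy $(*)$. Let $H$ be a closed reductive subgroup scheme of a reductive $R$-group scheme $G$, and put $C=G/H$. Then the map
\[
G(R)\backslash C(R)\to G(K)\backslash C(K)
\]
is a bijection onto the set of unramified elements.
\end{thm}

It is derived from the following result.

\begin{thm}\label{B}
Let $R$ satisfy $(*)$ and let $G$ be a reductive $R$-group scheme. Then $H^1(R,G)\to H^1(K,G)$ is a bijection onto the set of unramified elements.
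\end{thm}

When $C$ is a torus, we recover both purity theorems of \cite{Pa1} for this larger class of rings.

\begin{cor}\label{C}
Let $R$ satisfy $(*)$. Let $\mathcal F(S)$ be either $C(S)/\mu(G(S))$, with $\mu$ as above, or the cokernel of $(G/Z)(S)\to H^1_{\rm fppf}(S,Z)$, with $Z$ a closed central subgroup scheme of a semi-simple $R$-group scheme $G$. Then the following sequence is exact:
\[
1\to\mathcal F(R)\to\mathcal F(K)\to\bigoplus_{{\rm ht}\,\mathfrak p=1}\mathcal F(K)/\mathcal F(R_{\mathfrak p}).
\]
\end{cor}

\begin{rem}
One would like Theorem \ref{B} for every regular semi-local domain. \emph{This is not proved here.} The bound $\dim B\le3$ is used twice: for embedded resolution in Proposition \ref{dominate}, and in Lemma \ref{length}.
\end{rem}

Panin's theorem was extended to all regular semi-local domains containing a field in \cite{Pa2}. Purity for $H^1(-,G)$ is proved in \cite{CTS} in dimension two, and results for particular groups are surveyed in \cite[\S3.2]{Ce}. The recent paper \cite{PG} lists the conjecture as open even for smooth varieties. Our main concern is purity over \emph{ramified} rings, and the smooth case serves as an auxiliary step. The injectivity in Theorem \ref{B}, which is also needed for purity in Theorem \ref{A}, is the Grothendieck--Serre conjecture. For rings containing a field it is due to Fedorov and Panin \cite{FP,Pa3}, and for unramified rings to Liu \cite{Liu}. Ramified cases are treated by Guo \cite{Gu} (quasi-split groups in dimension two) and by Tursunbaev \cite{Tu} (special orthogonal groups, with $2$ invertible).

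\emph{The method.} The norm maps used in \cite{Pa1} do not exist for non-commutative $C$. Instead, we first extend an unramified torsor to a birational model of $\Spec R$. Such a model can be reached by blow-ups whose fibres are points and projective lines. What we then descend along these blow-ups is the property that our class is \emph{pulled back from an unramified class on a smooth $\mathbb Z$-scheme}. Each step of the descent uses purity for smooth schemes in a global form, in which variables are adjoined instead of localizing.

Section \ref{prelim} contains preliminaries. Sections \ref{line}--\ref{smooth} treat smooth schemes. The blow-ups are constructed in Section \ref{towers}, and torsors are extended to models in Section \ref{extend}. The descent is carried out in Section \ref{descent}. The theorems are proved in Section \ref{proofs}.

\section{Lattices and flexible rings}\label{prelim}

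We use the following results, in which $G$ is reductive.
\begin{itemize}
\item[(R1)] Over a Noetherian semi-local ring that is flat and geometrically regular over a Dedekind ring, generically isomorphic $G$-torsors are isomorphic \cite{Liu}.
\item[(R2)] Let $A$ be semi-local, $G$ an $A$-group scheme, and $Q$ a $G$-torsor on $\PP^1_A$. The restrictions of $Q$ to any two sections are isomorphic. If $Q$ is trivial on the closed fibres, it comes from $A$ \cite[Thm.~3.5, Prop.~3.1]{CF}.
\item[(R3)] Over a field $k$, a $G$-torsor on $\PP^1_k$ that is trivial at a rational point is induced from $\cO(1)$ by a cocharacter of $G$ \cite{Gi,An}.
\item[(R4)] On an excellent regular scheme of dimension $\le3$, the support of any divisor acquires strict normal crossings after finitely many blow-ups in regular centres \cite{CJS}.
\item[(R5)] If $G$ splits over a finite \'etale cover of the base, it has a smooth projective $(G\times G)$-equivariant compactification \cite{Na}; see also \cite{Li}.
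\end{itemize}
Over a regular affine base, $G$ embeds in some $\SL_N$ with affine quotient, and any affine $G$-scheme of finite type embeds equivariantly in a linear representation \cite{Th,Al}. Over a connected regular base, $G$ is the twist of a split group $G_0$ by a torsor under a group $\Gamma=G_0^{\rm ad}\rtimes(\text{finite group})$.

A \emph{lattice} $\Lambda$ on a regular scheme is a $G$-torsor on an open subset containing all points of codimension $\le1$. The associated vector bundle extends to a reflexive sheaf $M$. As $\GL_N/G$ is affine, $\Lambda$ extends uniquely to the locus where $M$ is locally free \cite[\S6]{CTS}. We always extend it in this way, and call it \emph{regular} there. The complement $\Sing\Lambda$ has codimension $\ge3$, and its formation commutes with flat maps of regular schemes. A torsor on a dense open subset whose generic fibre is unramified extends to a lattice, by gluing at the finitely many missing points of codimension one.

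For a Noetherian ring $B_0$, let $B_0(\mathbf t)$ be obtained from $B_0[t_1,t_2,\dots]$ by inverting the polynomials whose coefficients generate $B_0$. It is Noetherian of the same dimension, and its maximal ideals are extended from $B_0$. A Noetherian ring is \emph{of generic type} if its quotient by some ideal inside the Jacobson radical has the form $B_0(\mathbf t)$. It is \emph{flexible} if it is semi-local or of generic type. Flexibility passes to finite algebras, since these are defined using finitely many $t_i$. Hence it also passes to henselizations along ideals.

\begin{lem}\label{choose}
Let $A$ be flexible and $\Omega\subset\A^M_A$ constructible. Suppose that the interior of each closed fibre of $\Omega$ has a rational point. Then some element of $A^M$ reduces into $\Omega$ at every maximal ideal.
\end{lem}

\begin{proof}
If $A$ is semi-local, use the Chinese remainder theorem. Otherwise we may assume $A=B_0(\mathbf t)$, and we take $M$ variables that do not occur in the definition of $\Omega$.
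\end{proof}

In particular, projective modules of constant rank are free, and each ideal $I$ has an element lying only in those maximal ideals that contain $I$. For $g\in A$, let $A^g$ be the localization at the set of all maximal ideals not containing $g$. These are exactly the maximal ideals of $A^g$, and Lemma \ref{choose} holds for $A^g$ too. Moreover $A^g=\varinjlim A[1/g']$, where $g'$ runs over the multiples of $g$ lying in the same maximal ideals as $g$. Replacing $g$ by such a $g'$ is called \emph{enlarging} $g$.

Fix a semi-local localization $\oo$ of $\mathbb Z$. A Noetherian ring of finite dimension is \emph{pro-smooth} if it is a filtered colimit of \'etale algebras over a polynomial ring, in at most countably many variables, over a smooth $\oo$-algebra. Lattices and finitely presented data over a pro-smooth ring descend to a smooth affine $\oo$-scheme over which the ring is flat.

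\section{Torsors on the projective line}\label{line}

The next proof combines the modifications of \cite{FP,CF} with Quillen's patching argument \cite{Qu}.

\begin{prop}\label{P1}
Let $A=\bar A^g$ be normal, with $\bar A$ flexible, and let $G$ be reductive over $A$. There is $m\ge1$ with the following property. Let $S$ be a Noetherian $A$-algebra, $Q$ a $G$-torsor on $\PP^1_S$ trivial along $t=1$, and $Q'$ its pull-back under $t\mapsto t^m$. Then for $a\in\{0,1\}$ there is $P\in S[t]$ with $P(a)=1$ such that $Q'$ is isomorphic over $S[t,1/P]$ to the constant torsor $Q|_{t=a}$.
\end{prop}

\begin{proof}
By Lemma \ref{choose}, $A$ is an LG-ring, so $G$ has a maximal torus \cite{GN}. Hence $G$ splits over a finite \'etale $A$-algebra $A_1$ of constant degree. We may assume that $A_1=A[t]/(h)$ with $h$ monic and $h(0)h(1)$ invertible. Indeed, Lemma \ref{choose} reduces this to the residue fields. It is clear for the infinite ones. For the finite ones it holds after tensoring $A_1$ with an \'etale algebra that is inert there, of large prime degree.

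Choose $m_0$ such that the $m_0$-th power of any cocharacter of a fibre of $G$ is the product of a cocharacter of the radical and one coming from $G^{\rm sc}$. Put $m=m_0\deg h$.

Suppose first that $S$ is local with residue field $k$. We claim that $Q'$ is trivial off $h=0$. Let $\lambda$ be the cocharacter given by (R3) for $Q_k$, and write $\lambda^{m_0}=\lambda_1\lambda_2$ as above. The central factor $\lambda_1$ is determined by the degree of the induced $G/G_{\rm der}$-torsor, so it extends to $S$. The torsor $Q'_k$ is obtained from the trivial one by regluing along $h=0$ by means of $\lambda^{m_0}(h)^{\pm1}$.

By (R2) and smoothness, $Q'$ is trivial on the completion $(A_1\otimes S)[[h]]$. Fix a trivialization there. In it, the modification of the closed fibre is undone by the product of $\lambda_1(h)^{\mp1}$ and an element coming from $G^{\rm sc}((A_1\otimes k)((h)))$. The latter group is generated by root subgroups. So this product lifts to $G((A_1\otimes S)((h)))$. Regluing $Q'$ by the lift makes the closed fibre trivial. By (R2) the reglued torsor is trivial, which proves the claim.

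In general, $Q'$ is therefore trivial over $S[1/f_i][t,1/h]$ for some $f_i$ generating the unit ideal. Put $S_0=S[t,1/h]$ and $S_1=S_0[z,1/h(t+z)]$. The trivialization gives an isomorphism $Q'(t)\cong Q'(t+z)$ over $S_1[1/f_i]$ which is the identity at $z=0$. It is thus defined over
\[
S_0\times_{S_0[1/f_i]}S_1[1/f_i]=\varinjlim_N S_0[z_N,1/h(t+f_i^Nz_N)],\qquad z=f_i^Nz_N,
\]
and hence at a finite stage $N$, which we take to be the same for all $i$. Write $1=\sum a_if_i^N$ and $c_j=\sum_{i\le j}a_if_i^N$. After inverting all $h(a+c_j(t-a))$, consecutive torsors in the sequence $Q'(a+c_j(t-a))$ are isomorphic. The first is $Q|_{t=a}$ and the last is $Q'$.
\end{proof}

\section{A homotopy with controlled singularities}

Let $A$ be a flexible pro-smooth domain and $\bar A$ its normalization in a finite \'etale algebra over its fraction field. Let $g\in\bar A$ be such that $\bar A[1/g]$ is \'etale over $A$, and put $A^\circ=\bar A^g$.

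\begin{thm}\label{homotopy}
Let $G$ be reductive over $\bar A[1/g]$. Let $\Lambda$ be a generically trivial lattice whose singular locus $Z$ is closed in $\Spec\bar A$. Then there are a closed set $Z^+\supset Z$ of $\Spec\bar A$, with the same closed points as $Z$, and a $G$-torsor $Q$ on an open subset of $\PP^1_{A^\circ}$ such that:
\begin{itemize}
\item[\rm(a)] $Q$ is defined and trivial along $t=1$;
\item[\rm(b)] away from $Z^+$, $Q$ is defined on the whole of $\PP^1$, and $Q|_{t=0}\cong\Lambda$.
\end{itemize}
\end{thm}

As in the work of Guo and Liu on constant groups \cite{GL}, we move $\Lambda$ to a rational variety and extend it in codimension two. We do so equivariantly, which takes the place of Panin's equating of group schemes. The two-parameter family in Step 4 is modelled on \cite{Liu}. Finite residue fields require a standard approximation lemma.

\begin{lem}\label{avoid}
Let $k$ be a field and $\Omega\subset\A^M_{k[t]}$ a closed set. Suppose that its generic fibre has codimension $\ge2$ and that each closed fibre omits a rational point. Let $a\in k^M\setminus\Omega_0$ and $0\ne v\in k^M$. For all large $r$ there is a section $\delta=a+\dots+vt^r$ avoiding $\Omega$.
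\end{lem}

\begin{proof}
The constant section $a$ meets $\Omega$ over a finite set $T\not\ni0$. Consider the $w\in k[t]^M$ with leading coefficient $v$ such that $a+w$ avoids $\Omega$ over $T$. They are Zariski dense in $k(t)^M$. Choose one for which the line $a+\lambda w$ misses the generic fibre of $\Omega$. This line meets $\Omega$ only over a finite set $T'$. Take for $\lambda$ a monic polynomial of the required degree, equal to $1$ on $T$ and to $0$ on $(T'\cup\{0\})\setminus T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homotopy}]
We may assume that $\bar A$ is a domain and $g\ne0$. Let $\partial$ be the set of maximal ideals containing $g$.

\emph{Step 1: a finite type model.} There are an integral flat projective $\oo$-scheme $\bar V$, a smooth affine open $V\subset\bar V$ of relative dimension $n\ge1$, and a map $x:\Spec\bar A\to\bar V$ with $x^{-1}(V)=\{g\ne0\}$, such that $G$ and $\Lambda$ come from $V$. We may arrange that $\Lambda$ is generically trivial on $V$ and that $x^{-1}(\bar Z)=Z$, where $\bar Z$ is the closure of its singular locus. Apply (R1) at the generic points of the closed fibres of $V/\oo$. This trivializes $\Lambda$ off a closed set $D$ that is nowhere dense in each fibre.

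Let $X\to V$ be a $\Gamma$-torsor that twists $G_0$ into $G$, and let $d$ be the relative dimension of $X/\oo$. Embed $\Gamma$ in a special linear group, and write the associated vector bundle as a summand of a free one. This embeds $X$ equivariantly in $V\times W$, where $W$ is a space of matrices. Let $\bar X$ be the closure of $X$ in $\bar V\times\PP(W\oplus\oo)$. Over $V$ it is \'etale locally a product, with fibres of dimension $d-n$. Let $\bar D_X\supset\bar Z_X$ be the closures of the preimages in $X$ of $D$ and of $\Sing\Lambda$. Their fibres over $\oo$ have dimensions at most $d-1$ and $d-2$.

\emph{Step 2: a lattice on a space of forms.} Let $F_1,\dots,F_{n-1}$ be the spaces of forms of certain degrees on a projective space containing $\bar V$. Let $F_n,\dots,F_d$ be the spaces of forms of certain degrees for the Segre embedding of $\bar X$. The degrees are fixed in Step 3. Put $\cB=\prod\PP(F_i)$ and
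\[
\cI=\{(y,b)\in\bar X\times\cB: b_1(y)=\dots=b_d(y)=0\}\xrightarrow{\ \pi\ }\cB .
\]
Let $\cI_D,\cI_Z$ be the parts over $\bar D_X,\bar Z_X$, and put $\Delta=\pi(\cI_D)$ and $\Xi=\pi(\cI_Z)$. The set $\Xi$ has codimension $\ge2$ in each fibre of $\cB/\oo$.

Let $O\subset\cB$ be the set over which the fibre of $\cI_D$ is either empty, or one rational point that lies over $X$ and at which $\pi$ is \'etale. The set $O$ is open, and $\cI_D\to\cB$ is a closed immersion over it. Take the locus in $\pi^{-1}(O)$ that lies over $X$ and where $\pi$ is \'etale, and remove $\pi^{-1}(\Delta)\setminus\cI_D$. The result is a Nisnevich neighbourhood $\cI'$ of $\Delta\cap O$.

Glue the pull-back of $\Lambda$ to $\cI'$ with the trivial $G_0$-torsor on the complement of the closure of $\Delta\cap O$. We obtain a $\Gamma$-equivariant lattice $\mathcal Q$ on $\cB$. It is equivariantly trivial off $\Delta$ and regular on $O\setminus\Xi$. The closed set $\Sigma=\Sing\mathcal Q\setminus O$ has codimension $\ge3$, hence codimension $\ge2$ in each fibre.

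Now twist all these $\Gamma$-schemes by the torsor $x^*X$ over $A^\circ$, keeping the notation. This does not change them \'etale locally, so all fibre dimensions are preserved. The modules $F_i$ remain free. The torsor $\mathcal Q$ becomes a $G$-torsor. The scheme $X$ acquires a diagonal section $e$, along which the pull-back of $\Lambda$ restricts to $\Lambda$.

\emph{Step 3: the choice of forms.} Choose successively $b_1,\dots,b_{n-1}$ with coefficients in $\bar A$ and vanishing on $x$. Then choose $b_n,\dots,b_d$ over $A^\circ$, vanishing on $e$. At each maximal ideal we require that
\begin{itemize}
\item[(i)] $b_1,\dots,b_{n-1}$ have no common zero on $\bar Z$ except possibly $x$;
\item[(ii)] outside $\partial$: the differentials of the $b_i$ at $e$ are independent, $b_1,\dots,b_{d-1}$ cut out a finite subset $\Pi$ of $\bar D_X$, and $b_d$ has no zero on $\Pi\setminus\{e\}$.
\end{itemize}
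To achieve this, let each form have a differential independent of the preceding ones, and let it be nonzero on each component of the preceding intersections that is not in its base locus. On $\bar X$ that base locus is the fibre over $x$ for $i<n$, and is $e$ for $i\ge n$. Then (i) and (ii) follow from the dimension bounds in Step 1, because the fibres of $\bar Z$ have dimension $\le n-2$.

Such forms exist by Lemma \ref{choose}: in degree one for rings of generic type, and in large degrees for semi-local rings. In the latter case we take the last degree so large that $F_d$ interpolates arbitrary values on $\Pi\cup\{e\}$. Choose also $c\in F_d$ without zeros on $\Pi\cup\{e\}$.

Put $b=(b_1,\dots,b_d)$ and $b_\infty=(b_1,\dots,b_{d-1},c)$. The section $(e,b)$ lies in $\cI'$, so $b^*\mathcal Q\cong\Lambda$. The section $b_\infty$ avoids $\Delta$. Let $Z_1\subset\Spec\bar A$ be the closed set over which $b_1,\dots,b_{n-1}$ have a common zero on $\bar Z$. By (i), it misses $\partial$.

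\emph{Step 4: the choice of a curve.} Regard $\Delta,\Xi,\Sigma$ as cones in $\prod F_i$, and include in each of them the tuples with a zero component. For a polynomial $\delta(s)$ of degree $r$ with values in $\prod F_i$ and with $\delta(0)=b_\infty$, put
\[
\beta(s,t)=\bigl(\delta_1(s),\dots,\delta_{d-1}(s),\ b_d+(t^2-t)\delta_d(s)\bigr),\qquad \gamma_\epsilon(t)=\beta(\epsilon t,t).
\]
We choose $\delta$ over $A^\circ$ so that the following holds at each maximal ideal:
\begin{itemize}
\item[(iii)] $\delta$ avoids $\Xi$, and its leading coefficient is not in $\Delta$;
\item[(iv)] $\gamma_1$ avoids $\Sigma$, and it also avoids $\Xi$ if the maximal ideal is not in $Z$.
\end{itemize}
At $t=0,1$ the value $\delta(t)=b_\infty$ is admissible. At any other point $t$ the inadmissible values have codimension $\ge2$. For rings of generic type, a general $\delta$ with $r=1$ therefore works. For semi-local rings we use Lemma \ref{avoid} with $a=v=b_\infty$. An admissible rational value exists at $t\ne0,1$: since $k(t)$ has at least three elements, we can take $\delta_i=b_i$ for $i<d$ and choose $\delta_d$ so that neither $\delta_d$ nor $b_d+(t^2-t)\delta_d$ has a zero on $\Pi\cup\{e\}$. In both cases Lemma \ref{choose} gives $\delta$.

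Homogenize $\beta$ on $\PP^1\times\PP^1$. The closed set $\beta^{-1}(\Xi)$ misses $\{t=\infty\}$ by (iii), and it meets $\{s=0\}$ only over $Z_1$. At $\epsilon=0$ the curve $s=\epsilon t$ degenerates to the union of these two lines. So the closed subset of $\Spec A^\circ[\epsilon]$ over which this curve meets $\beta^{-1}(\Xi)$ is annihilated by a polynomial $f+\epsilon p(\epsilon)$, where $f\in\bar A$ lies in no ideal of $\partial$.

Enlarge $g$ so that $p$ is defined over $\bar A[1/g]$. Put $\epsilon=g^Nu$ with $u\in\bar A$ and $N$ large. Then $f+\epsilon p(\epsilon)\in f+g\bar A$ also lies in no ideal of $\partial$. By Lemma \ref{choose}, choose $u$ so that $\epsilon$ is invertible in $A^\circ$ and $\gamma_\epsilon$ satisfies (iv). This is possible because these conditions are open and hold for $\epsilon=1$.

We get a morphism $\gamma_\epsilon:\PP^1_{A^\circ}\to\cB\setminus\Sigma$ that sends $0$ to $b$ and $\infty$ outside $\Delta$. Let $Z^+$ be the closure in $\Spec\bar A$ of the set over which it meets $\Xi$. This set misses $\partial$, and by (iv) its other closed points lie in $Z$. Take $Q=\gamma_\epsilon^*\mathcal Q$ and apply the automorphism of $\PP^1$ that fixes $0$ and exchanges $1$ and $\infty$.
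\end{proof}

\section{A purity theorem for smooth schemes}\label{smooth}

\begin{thm}\label{S}
Let $A$ be a flexible pro-smooth domain and let $G$ be reductive over $A$.
\begin{itemize}
\item[\rm(a)] Every generically trivial $G$-torsor over $A$ is trivial.
\item[\rm(b)] Every lattice is generically isomorphic to a $G$-torsor over $A$.
\end{itemize}
\end{thm}

\begin{lem}\label{Nis}
Let $A\to A'$ be \'etale and an isomorphism over $Z=\Sing\Lambda$. If the conclusion of {\rm(b)} holds for $\Lambda_{A'}$, it holds for $\Lambda$.
\end{lem}

\begin{proof}
Shrinking $A'$, write $A'=\bar A[1/g]$ as in the preceding section. Twist by the given torsor over $A'$ and apply Theorem \ref{homotopy}. Choose $f\in\bar A$ that vanishes on $Z^+$ and lies only in the maximal ideals of $Z$. Apply Proposition \ref{P1} over $A^\circ[1/f]$, twist back, and enlarge $g$. We obtain a torsor $Q'$ on an open subset of $\A^1_{A'}$ that contains $\{t=1\}$ and $\{f\ne0\}$, together with an isomorphism $Q'\cong\Lambda$ over $A'[1/f][t,1/P]$, where $P(0)=1$.

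For large $N$ the polynomial $P_1(u)=f^NP(g^Nu)$ lies in $f^N+gu\bar A[u]$. By Lemma \ref{choose} there is $u\in\bar A$ with the following two properties. At the maximal ideals in $Z$, the section $t=g^Nu$ lies in the domain of $Q'$ (the value $t=1$ is admissible). At the other maximal ideals, $P_1(u)\ne0$ (the value $u=0$ is admissible).

Put $D=\Spec\bar A/(fP_1(u))$. The closed points of $D$ lie in $Z$. Hence $D\subset\Spec A'$, and $E'=Q'|_{t=g^Nu}$ is a torsor over all of $A'$, isomorphic to $\Lambda$ off $D$. The map $D\to\Spec A$ is finite and unramified. It is injective on closed points, with trivial residue field extensions, so it is a closed immersion. If it is surjective, then $A\to A'$ has a retraction and we are done. Otherwise, an open subset of $\Spec A'$ is a Nisnevich neighbourhood of the proper closed subset $D\subset\Spec A$. Glue $E'$ on it with $\Lambda$ on $\Spec A\setminus D$.
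\end{proof}

\begin{lem}\label{hens}
If {\rm(b)} holds in dimensions less than $\dim A$, and $A$ is henselian local, then {\rm(b)} holds for $A$.
\end{lem}

\begin{proof}
We use formal patching, as in \cite{HHK}. We may assume that $A$ is the henselization of a local ring of a smooth $\oo$-scheme, of dimension $n\ge3$. Choose regular parameters $x_1,\dots,x_{n-1},t$, with $x_1=p$ if the residue field $k$ has characteristic $p>0$. By hypothesis we may change $\Lambda$ so that it is regular at $\mathfrak p=(x_1,\dots,x_{n-1})$. Write $\hat A=B_1[[t]]$, where $B_1$ is complete regular local with maximal ideal $\mathfrak n=(x_1,\dots,x_{n-1})$. By Hensel's lemma $G_{\hat A}$ comes from $B_1$.

Singular loci have codimension $\ge3$, so a lattice restricts to a lattice on any regular divisor. Iterating, we see that $\Lambda_{k((t))}$ extends to $k[[t]]$. It is therefore constant. Lift this constant torsor to torsors $E_0$ over $B_1$ and $E$ over $A$; then $E_{0,\hat A}\cong E_{\hat A}$. Let $A_1$ and $A_2$ be the $\mathfrak n$-adic completions of $B_1[t^{-1}]$ and $B_1((t))$. By Hensel's lemma, $\Lambda\cong E_0$ over $A_2$.

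By formal gluing modulo the powers of $\mathfrak n$ and Grothendieck's existence theorem, coherent sheaves on $\PP^1_{B_1}$ are equivalent to pairs of finite modules over $\hat A$ and $A_1$, identified over $A_2$. Embed $\Lambda$ and $E_0$ in the spaces of frames of their associated sheaves, take projective closures, and patch the graded coordinate rings with their $G$-actions. Remove the hyperplane at infinity. The resulting $G$-scheme over $\PP^1_{B_1}$ restricts to $E_0$ over $A_1$, and to $\Lambda$ on the regular locus in $\Spec\hat A$.

The set $\Sing\Lambda_{\hat A}$ is finite over $B_1$ and does not dominate it. By flat descent we get a torsor on $\PP^1$ over the fraction field of $B_1$, equal to $E_0$ at infinity. By (R3), applied after twisting, it is generically isomorphic to $E_0$. So $\Lambda\cong E$ over the fraction field of $\hat A$. Artin approximation gives such an isomorphism over the fraction field of $A$.
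\end{proof}

\begin{proof}[Proof of Theorem \ref{S}]
(a) For semi-local $A$ this is (R1). Otherwise apply Theorem \ref{homotopy} with $\bar A=A$, $g=1$ and $Z=\emptyset$, and then Proposition \ref{P1} with $a=0$ and $a=1$. By Lemma \ref{choose} some $t\in A$ makes both polynomials invertible. Evaluation at this $t$ trivializes the torsor.

(b) Let $A$ be henselian along an ideal $I$, possibly zero, and put $r=\dim A/I$. We use lexicographic induction on $(\dim A,r)$. The case $r=0$ is Lemma \ref{hens}.

Let $r>0$. The semi-local ring of the generic points of the $r$-dimensional components of $V(I)$ has smaller dimension than $A$. So we may assume that $\Lambda$ is regular at these points. Put $Z=\Sing\Lambda$. Then $Z\cap V(I)$ has dimension less than $r$. By induction, (b) holds for the components of the henselization along $Z\cap V(I)$. So its conclusion holds for $\Lambda$ on some \'etale neighbourhood $\Spec A'$ of that set. The pair $(Z,Z\cap V(I))$ is henselian, so this neighbourhood has a section over $Z$. Shrink it and apply Lemma \ref{Nis}.
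\end{proof}

\begin{cor}\label{pull}
Let $\Lambda$ be a lattice on a smooth quasi-projective $\oo$-scheme $V$. Let $S$ be a semi-local domain, and let $\Spec S\to V$ send the generic point $\eta$ into the regular locus of $\Lambda$. Then $\Lambda_\eta$ extends to a torsor over $S$.
\end{cor}

\begin{proof}
Apply Theorem \ref{S}(b) to the semi-local ring of the images of the closed points. By (R1), the resulting torsor is isomorphic to $\Lambda$ at the image of $\eta$.
\end{proof}

\section{Towers of blow-ups}\label{towers}

An \emph{elementary blow-up} of an integral Noetherian scheme is a blow-up whose centre is locally defined by a regular sequence of length two. A \emph{tower} is a finite composite of elementary blow-ups. The schemes in a tower may be singular.

A finite family of effective Cartier divisors on an integral Cohen--Macaulay scheme is \emph{proper} if, at each point, the equations of the members through that point form a regular sequence. A \emph{monomial} is a rational function whose divisor is an integral combination of members. Blow up the intersection of two members $D_1,D_2$, and let $\cE$ be the exceptional divisor. The charts $A[T]/(z_1-Tz_2)$ show that the new scheme is Cohen--Macaulay, and that $\cE$, $D_1-\cE$, $D_2-\cE$ and the pull-backs of the other members form a proper family.

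Such blow-ups make any finite set of monomials locally totally ordered by divisibility, by the argument of \cite{Go}. Namely, let $\sum a_iD_i$ be the divisor of a ratio of two of them. Among intersecting pairs with $a_i>0>a_j$, blow up one that maximizes $a_i-a_j$. That pair is separated, and each new pair has a smaller difference. So the process stops.

The proof of the next lemma is adapted from MacLane's theory of key polynomials \cite{ML}.

\begin{lem}\label{euclid}
Let $F$ be a field and $\Phi_0\subset F(t)^*$ a finite set. There is a finite set $\Psi\subset F^*$ with the following property. Let $T$ be an integral Cohen--Macaulay scheme with function field $F$, and suppose that $\Psi$ consists of monomials for a proper family on $T$. Then $\Phi_0$ consists of monomials for a proper family on some tower over $\A^1_T$.
\end{lem}

\begin{proof}
Choose a finite set $\Phi\ni t$ of non-constant monic polynomials that contains, up to constants, the non-constant numerators and denominators of the elements of $\Phi_0$. For $\varphi,\psi\in\Phi$ with $\deg\varphi\le\deg\psi$, consider the expansion
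\begin{equation}\label{exp}
\psi=\sum\psi_i\varphi^i,\qquad\deg\psi_i<\deg\varphi .
\end{equation}
By descending induction on $\deg\varphi$, enlarge $\Phi$ so that each $\psi_i$ is a constant or a constant multiple of an element of $\Phi$. Let $\Psi$ consist of all nonzero constants used. List $\Phi$ as $\varphi_1=t,\varphi_2,\dots$ by non-decreasing degree, and let $M_j$ be the group generated by $F^*$ and $\varphi_1,\dots,\varphi_j$.

We construct towers with proper families for which $\Psi$ and $\varphi_1,\dots,\varphi_j$ are monomials. Each will be covered by charts that are generated over affine opens of $T$ by elements of $M_j$, and on which all members have equations in $M_j$. For $j=1$ take $\A^1_T$ and add the divisor $t=0$.

Given the $j$-th tower, put $\psi=\varphi_{j+1}$. The nonzero terms of \eqref{exp}, for $\varphi=\varphi_1,\dots,\varphi_j$, are monomials. Blow up to make them locally totally ordered; this preserves the description of the charts. Locally, let $m_\varphi$ be a term of \eqref{exp} dividing all the others, and let $m$ be one of the $m_\varphi$ divisible by all the others. The regular functions $\psi/m$ define an effective Cartier divisor, which we add to the family. It remains to check that the family stays proper. As the scheme is Cohen--Macaulay, it suffices to show that $\psi/m$ is a unit at each generic point $y$ of an intersection of old members.

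Take a valuation $w$ of $F(t)$ centred at $y$, and extend it to $\bar F(t)$. Let $\alpha$ be a root of $\varphi_1\cdots\varphi_j$ for which $w(t-\alpha)$ is largest. Define a valuation $w'$ by
\[
w'\Bigl(\sum a_i(t-\alpha)^i\Bigr)=\min_i w\bigl(a_i(t-\alpha)^i\bigr).
\]
Then $w'\le w$ on polynomials, and $w'=w$ on $M_j$ by the choice of $\alpha$. So $0\le w'\le w$ on a chart containing $y$. The centre of $w'$ thus generizes $y$ and lies on the same members. Hence it equals $y$.

The $w'$-initial form of a polynomial is a polynomial in the initial form of $t-\alpha$, which is transcendental over the graded field of $\bar F$. This initial form is non-constant if $\alpha$ is a root. Let $\varphi$ be the first of $\varphi_1,\dots,\varphi_j$ with a non-constant initial form. The coefficients in \eqref{exp} have smaller degree, so their initial forms are constant. Hence there is no cancellation in \eqref{exp}, and $w'(\psi)=w'(m_\varphi)\le w'(m)$. So $\psi/m$ is a unit at $y$.
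\end{proof}

\emph{Until the end of Section \ref{descent}}, $B$ is an excellent regular domain of dimension $\le3$, and $R$ is a semi-local ring of an integral affine scheme $X$ \'etale over $\A^d_B$. A \emph{model} is an integral scheme that is projective and birational over $\Spec R$.

\begin{prop}\label{dominate}
Any model is dominated by the last term of a sequence of models $\Spec R=Y_0\leftarrow\dots\leftarrow Y_l$ in which each $Y_{i+1}$ is dominated by a tower over $Y_i$.
\end{prop}

\begin{proof}
The model comes from the blow-up of an ideal $I$ on $X$. Flatten $I$ over $\A^d_B$ \cite{RG}. This gives a nonzero ideal $I_0\subset B[t_1,\dots,t_d]$ such that any modification of $\A^d_B$ making $I_0$ invertible also makes $I$ invertible. Apply Lemma \ref{euclid} $d$ times, starting with generators of $I_0$, and then apply (R4). We get a composite $B'\to\Spec B$ of blow-ups in regular centres, and a tower over $\A^d_{B'}$ on which the generators are monomials. A further tower makes $I_0$ invertible. Pull everything back along the flat map $\Spec R\to\A^d_B$.

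It remains to dominate by a tower the blow-up of a point $b$ of codimension three. Choose two ample divisors without common components whose equations are part of a regular system of parameters at $b$. Blow up their intersection, and then blow up the fibre over $b$. Both steps are elementary, and the ideal of $b$ becomes invertible.
\end{proof}

\section{Extending a torsor to a model}\label{extend}

Let $\Lambda$ be a lattice on $X$.

\begin{lem}\label{length}
There is a composite $B'\to\Spec B$ of blow-ups in regular centres such that the generic fibre of $\Lambda$ extends to a lattice on $X_{B'}$ which is regular at the generic points of all fibres over $B'$.
\end{lem}

\begin{proof}
Call $\xi\in\Sing\Lambda$ \emph{bad} if it is a generic point of its fibre. A bad point has codimension three and lies over a closed point $b$ of codimension three. So there are finitely many bad points. Put $O=\cO_{X,\xi}$, let $M$ be the reflexive $O$-module of $\Lambda$, and let $\ell(\xi)>0$ be the length of $\Ext^1(M,O)$.

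Choose a curve in the base that passes through $b$, is regular at $b$, and misses the other images of bad points. Resolve its singularities by blowing up points, and then blow up the curve. At each step the preimage of $\Sing\Lambda$ has codimension $\ge2$, so $\Lambda$ pulls back to a lattice. New bad points lie over old ones. It suffices to prove that $\ell(\xi')<\ell(\xi)$ for each bad point $\xi'$ over $\xi$, because the procedure then terminates.

Dualizing a resolution of $M^\vee$ of length one gives an exact sequence
\[
0\to M\to F_0\to F_1\to N\to0
\]
with $F_i$ free and $N$ of finite length. By local duality, $N$ has length $\ell(\xi)$. The blow-up is given by an equation $yT_0=zT_1$ in $\PP^1_O$. On it, the new reflexive sheaf is the kernel of $F_0\to F_1$, and the cokernel is
\[
N'={\rm coker}\bigl(yT_0-zT_1:N\otimes\cO(-1)\to N\otimes\cO\bigr).
\]
By local duality again, $\ell(\xi')$ is the length of $H^0_{\xi'}(N')$. The map $N\to H^0(N')$ is onto, because quotients of $N\otimes\cO(-1)$ have no $H^1$. The submodule $H^0_{\xi'}(N')$ of $H^0(N')$ maps to zero in the nonzero trivial bundle $N\otimes\cO_{\PP^1_{k(\xi)}}$. It is therefore a proper submodule, and $\ell(\xi')<\ell(\xi)$.
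\end{proof}

\begin{prop}\label{top}
The generic fibre of $\Lambda$ extends to a torsor on some model.
\end{prop}

\begin{proof}
Take $B'$ and the new lattice, with reflexive sheaf $M$, from Lemma \ref{length}. If $d=0$ we are done. Otherwise there is $e$ such that, in every fibre of $\A^d_{B'}$, the image of $\Sing\Lambda$ lies in a hypersurface of degree less than $e$. The functions $t_i-t_d^{e^i}$, for $i<d$, then define a smooth relative curve $X_{B'}\to T=\A^{d-1}_{B'}$ on which $\Sing\Lambda$ is quasi-finite.

Dualizing a surjection onto $M^\vee$, embed $M$ in a vector bundle $F$ so that it is a subbundle on the regular locus. By \cite{RG} there is a normal projective modification $T'\to T$ over which the strict transform of $F/M$ is flat. The kernel of the map from $F$ to this strict transform is flat over $T'$ and torsion-free on the fibres. So it is a vector bundle, and it extends $M$ from the regular locus. The preimage of $\Sing\Lambda$ is quasi-finite over $T'$ and misses the generic fibre. It thus has codimension $\ge2$ in a normal scheme. As $\GL_N/G$ is affine, the reduction to $G$ extends as well.
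\end{proof}

\section{Descent along an elementary blow-up}\label{descent}

Let $\Spec R\to S_0$ be a map to a connected smooth affine $\oo$-scheme, and let $G\subset\SL_N$ be reductive over $S_0$. Products and tangent bundles are taken over $S_0$. We treat two cases together.
\begin{itemize}
\item[(P)] A $G$-torsor $E_K$ over $K$ is given. Put $L=\SL_N$ and $\cX=\SL_N/G$.
\item[(T)] A $G$-torsor $E$ over $S_0$ is given. Put $L=G$ and $\cX=E$.
\end{itemize}
Embed $\cX$ equivariantly in a representation $\A^k$ of $L$, and let $s$ be the relative dimension of $\cX$.

Let $Y$ be a model with generic point $\eta$. A \emph{lift} of $Y$ is an $S_0$-morphism $\phi:Y\to V$ to a connected smooth quasi-projective $S_0$-scheme, subject to the following condition. In case (P), $V$ carries a lattice $\Lambda$, regular at $\phi(\eta)$, with $\Lambda_\eta\cong E_K$. In case (T), $E_V$ is generically trivial. A lift of $Y$ gives a lift of every model dominating $Y$.

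\begin{thm}\label{D}
Let $\pi:Y\to Y_0$ be an elementary blow-up of models. If $Y$ has a lift, then so does $Y_0$.
\end{thm}

We change $V$ so that the fibres of $\pi$ become unobstructed curves on it, in the spirit of \cite{KMM}, and then pass to a space of maps. The change of $V$ is a form of N\'eron's smoothening.

\begin{proof}
By a \emph{line} we mean a one-dimensional fibre of $\pi$ over a closed point. We may assume that there is one. Each line bundle on $Y$ has bounded degree on the lines.

\emph{Step 1: general position.} We claim that the lift can be chosen together with:
\begin{itemize}
\item[--] an effective divisor $D\subset V$ such that $\phi^{-1}(D)$ contains no line;
\item[--] a map $\rho:V\setminus D\to\cX$ whose associated $G$-torsor, in case (P), is isomorphic to $\Lambda$ at the generic point of $V$ and at $\phi(\eta)$;
\item[--] a matrix $J\in\GL_k(V\setminus D)$ with $J(\cO^s\oplus0)=\rho^*T_{\cX}$.
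\end{itemize}
Choose sections $x_j$ of an ample bundle $\mathcal L$ whose non-vanishing loci are affine and cover $V$. The open set $\{\sum t_jx_j\ne0\}$ in an affine space over $V$ is affine. Call its ring $B_0$. By Theorem \ref{S}, and because projective modules are free, $\rho$ and $J$ exist over $B_0(\mathbf t)$. So they exist on an open subset of some $\A^M_V$ that surjects onto $V$. Adding variables, we may take this subset to be $\{P\ne0\}$, where $P=\sum P_It^I$ and the $P_I$ are sections of a power $\mathcal L^l$ without common zeros. In case (P), by (R1), the torsor of $\rho$ is isomorphic to $\Lambda$ at every point where both are defined.

Next we find a ratio $\tau=y_1/y_0$ of sections of a very ample bundle on $Y$ that is defined and non-constant on every line. Let $\cO(1)$ be very ample and $n>\dim Y_0$. On a geometric line, consider the sections of $\cO_Y(n)$ that vanish identically or have all their zeros in a given finite set. They have codimension $\ge n$. So over a finite \'etale extension of $R$ with large residue fields, some section vanishes on no line. Let $y_0$ be its norm. In the same way, find $y_1$ which on each line is nonzero and has a zero outside $\{y_0=0\}$. Pass to powers of equal degree.

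Complete $y_0,y_1$ to a morphism $y:Y\to\PP^{M'}$, and substitute $t_j=\tau^{q^j}$. For large $q$, the exponents of $\tau$ in $P$ differ by more than the degree of $\phi^*\mathcal L^l$ on any line. At a zero of $\tau$ the nonzero terms then have distinct orders, so $P$ vanishes on no line. The lift $(\phi,y):Y\to V\times\PP^{M'}$, with $D$ defined by $y_0$ times the homogenization of $P$, proves the claim.

\emph{Step 2: making the lines unobstructed.} Fix a projective embedding $y'$ of $Y$ over $R$, with target $\PP^{M''}$. Replace $V$ by $V\times L\times\PP^{M''}$, and replace $\rho,J$ by $g\rho,gJ$, where $g$ is the coordinate in $L$. Replace $\phi$ by $\phi_n=(\phi,1,y'_n)$, where $y'_n$ is $y'$ with its coordinates raised to the $n$-th power. The integer $n$ will be chosen last.

Embed $V$ as a closed subscheme of an open subset $U$ of a projective space. Cover $D$ by finitely many affine opens of $U$. On each, choose a regular sequence $u_1,\dots,u_c$ defining $V$, a function $h$ that defines $D$ on $V$, and extensions of $\rho,J,J^{-1}$ with powers of $h$ as denominators. Choose also combinations $f_{s+1},\dots,f_k$ of the equations of $\cX$, with such denominators, satisfying
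\[
f_i(\rho+Jz)\equiv z_i\pmod{(u)+(z)^2}.
\]
Take integers $m'\gg m\gg0$, large compared with all the pole orders involved.

Blow up in $U$ the subscheme $m'D$ of $V$. Near the strict transform of $V$, which we identify with $V$, the blow-up is given by $u_i=h^{m'}u_i'$. So $V$ has a smooth neighbourhood $W$ in it. After shrinking $W$, the functions $h$ define a divisor $D_W$, and $W\setminus D_W$ is open in $U$. Extend $(W\setminus D_W)\times\A^k$ to an affine bundle over $W$ by using near $D_W$ the coordinates $z$ defined by
\[
x=\rho+h^mJz .
\]
Different local choices agree modulo $(u)\subset(h^{m'})$, up to bounded poles and a unit factor in $h$. So the transition maps are regular near $V$. The graph of $\rho$ extends to the section $z=0$ over $V$.

Consider the closure of $(W\setminus D_W)\times\cX$ in this bundle. It satisfies the equations $h^{-m}f_i(\rho+h^mJz)=0$. These have regular coefficients and reduce to $z_i=0$ modulo $h$. Near $D_W$ they define a smooth $W$-scheme of relative dimension $s$, which therefore coincides with the closure along $z=0$ over $V$. Let $V^\sharp\supset V$ be the $W$-smooth locus of the closure, and let $D^\sharp$ be the preimage of $D_W$. Then $V^\sharp\setminus D^\sharp$ is open in $U\times\cX$.

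The map $\phi_n:Y\to V^\sharp$ is a lift. In case (T) this is clear, thanks to the projection $x$ to $\cX$. In case (P) we must check that the torsor of $x$ extends to the local ring $O$ of each generic point of $D^\sharp$. That point lies over a generic point $v$ of $D$. As the torsor of $\rho$ is unramified, there is $g_v\in\SL_N(k(V))$, independent of $m$ and $m'$, with $g_v\rho\in\cX(\cO_{V,v})$. The map $\Spec\hat O\to U$ lands in $V$ modulo $h^{m'}$. By smoothness, it is congruent modulo $h^{m'}$ to a point $r\in V(\hat O)$. Then $x-\rho(r)$ is divisible by a high power of $h$, so $g_v(r)x\in\cX(\hat O)$. By weak approximation for $\SL_N$, some $\SL_N(k(V^\sharp))$-translate of $x$ lies in $\cX(O)$, as required.

For some $a$ independent of $n$, the product structure off $D^\sharp$ and the factor $L$ of $V$ give a map of bundles on $V$,
\[
T_U|_V(-aD)\oplus({\rm Lie}\,L\otimes\cO_V)\to T_{V^\sharp}|_V ,
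\]
which is surjective off $D$. The degree of $\phi_n^*D$ on a line does not depend on $n$, whereas the degree of $\phi_n^*\cO_U(1)$ is at least $n$. So for large $n$ the source is globally generated on every line, and $H^1$ of the target vanishes on every line. Renaming $V^\sharp$ as $V$, we have arranged that
\begin{equation}\label{free}
R^1\pi_*\phi^*T_V=0 .
\end{equation}
In case (T), moreover, $E_V$ is trivial near $\phi(\eta)$.

\emph{Step 3: a space of maps.} Present a twist of the ideal of the centre as the cokernel of a map $\mathcal F\to\cO^{r+1}$, where $\mathcal F$ is a vector bundle of rank $r$ on $Y_0$. The bundle $\mathcal F$ is pulled back from the product of a Grassmannian and a projective space. Over that product, let $\Theta$ be the scheme of homomorphisms $\mathcal F\to\cO^{r+1}$ of rank $\ge r-1$. It is smooth and quasi-projective over $S_0$. The projectivized cokernel $\tilde Y\subset\PP^r_\Theta$ is the blow-up of a smooth subscheme of codimension two in $\Theta$. We have a map $Y_0\to\Theta$ with $Y=\tilde Y\times_\Theta Y_0$.

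Let $\mathcal P$ be the blow-up of $\PP^r_\Theta$ along $\tilde Y$, with exceptional divisor $\cE$. All its fibres over $\Theta$ have dimension $r$; the same count appears in \cite[Lemma~2.1]{Tu}. As both schemes are regular, $\mathcal P\to\Theta$ is flat. Its base change to $Y_0$ is the blow-up of the regular immersion $Y\subset\PP^r_{Y_0}$.

Let $\mathcal M$ be a sufficiently high power of an ample bundle on $\PP^r_{Y_0}$. Multiply $V$ by a projective space, which preserves \eqref{free}, and use the Segre embedding. We may then assume that $V\subset\PP^M$ and $\phi^*\cO(1)=\mathcal M|_Y$. Lift the coordinates of $\phi$ to sections of $\mathcal M$, and append generators of $\cI_Y\otimes\mathcal M$ as further coordinates. This extends $\phi$ to a morphism $\Phi:\PP^r_{Y_0}\to\PP^M$, with $M$ increased.

Remove $\cE\times(\bar V\setminus V)$ from $\mathcal P\times\PP^M$, and let $\mathcal D$ be the dilatation of the rest along $\cE\times V$. That is, we adjoin the quotients of the equations of $V$ by the equation of $\cE$. Then $\mathcal D\to\mathcal P$ is smooth and quasi-projective, and $\Phi$ defines a section of it over $\mathcal P_{Y_0}$. The relative tangent bundle $\mathcal T$ along this section fits into an exact sequence
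\[
0\to\Phi^*T_{\PP^M}(-\cE)\to\mathcal T\to\phi^*T_V|_{\cE}\to0 .
\]
The last term has no higher direct images on $Y_0$, by \eqref{free}. Neither has the first, by the Euler sequence. Indeed, the derived image of $\cO(-\cE)$ on $\PP^r_{Y_0}$ is $\cI_Y$. All direct images of $\cI_Y$ on $Y_0$ vanish because $R\pi_*\cO_Y=\cO_{Y_0}$, and the higher ones of $\cI_Y\otimes\mathcal M$ vanish by the choice of $\mathcal M$. By flatness, $H^1(\mathcal T)$ vanishes on each fibre over $Y_0$.

Hence the $\Theta$-scheme of sections of $\mathcal D\to\mathcal P$, which is open in a Hilbert scheme, is smooth over $\Theta$ along the image of $Y_0$. Let $V'$ be the connected component of its smooth locus containing that image. It is quasi-projective. The universal section gives a map $\cE_{V'}\to V$ whose restriction to $\cE_{Y_0}$ factors through $\phi$.

Outside codimension two, $\cE_{V'}\to V'$ is a projective bundle. Choose a rational section defined at the image of $\eta$. We obtain a rational map $V'\dashrightarrow V$ which is defined in codimension one and at the image of $\eta$, and which induces $\phi$ on $\eta$. In case (T) it shows that $E_{V'}$ is generically trivial. In case (P) the pull-back of $\Lambda$ is defined near the image of $\eta$, gives $E_K$ there, and is unramified by Corollary \ref{pull}. So $Y_0\to V'$ is a lift.
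\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{B}]
By twisting, injectivity reduces to the triviality of every generically trivial torsor $E$.

Suppose first that $R$ is as in Sections \ref{towers}--\ref{descent}, and choose $\oo$ mapping to $R$. The group $G$ comes from a $\Gamma$-torsor. Since $R$ is semi-local, it is pulled back from a smooth affine $\oo$-scheme $\GL_r/\Gamma$. Likewise $E$ is pulled back from the scheme $\SL_N/G$ over it. This provides $S_0$ as in Section \ref{descent}. After shrinking $S_0$, the group $G$ splits over a finite \'etale cover.

In each of the cases (P) and (T), some model has a lift. In case (P), extend the unramified torsor $E_K$ to a lattice on $X$, after shrinking $X$, and then to a torsor on a model $Y$ by Proposition \ref{top}. Its vector bundle is pulled back from the product of a Grassmannian and a projective space. Take for $V$ the scheme of reductions of the universal bundle to $G$.

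In case (T), take for $V$ the twist by $E$ of the compactification in (R5). It is smooth. It is projective because a power of an ample bundle is linearizable \cite{Su}. It contains $E$ as a dense open subset, so $E_V$ is generically trivial. Take for $Y$ the closure in $V_R$ of a $K$-point of $E$.

By Proposition \ref{dominate} and Theorem \ref{D}, $\Spec R$ itself has a lift $\Spec R\to V$. In case (P), Corollary \ref{pull} extends $E_K$ to $R$. In case (T), (R1) shows that $E_V$ is trivial near the images of the closed points, so $E_R$ is trivial.

For general $R$, Popescu's theorem gives $R=\varinjlim R_\alpha$, where each $R_\alpha$ is an integral semi-local ring of a smooth $B$-scheme and $R_\alpha\to R$ sends non-units to non-units. Functions whose differentials form a basis of $\Omega_{R_\alpha/B}$ show that $R_\alpha$ is of the kind just treated. Injectivity passes to the limit.

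An unramified $K$-torsor extends to a torsor $\Lambda$ off $V(f_1,f_2)$, for some coprime $f_1,f_2\in R$. These data descend to some $R_\alpha$. There $f_1,f_2$ are still coprime, since a common non-unit factor would remain one in $R$. So $\Lambda$ is generically isomorphic to a torsor $E_\alpha$ over $R_\alpha$. By injectivity for the local ring of $R_\alpha$ at $\ker(R_\alpha\to R)$, the two torsors are isomorphic over that ring, and hence over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For each $R$-algebra $S$, the set $G(S)\backslash C(S)$ is naturally the kernel of $H^1(S,H)\to H^1(S,G)$. Injectivity follows from Theorem \ref{B} for $H$. An unramified orbit gives an unramified $H$-torsor, which extends to $R$ by the same theorem. The induced $G$-torsor is generically trivial, hence trivial by Theorem \ref{B} for $G$. So the orbit comes from $C(R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
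For the first functor, apply Theorem \ref{A} with $H=\ker\mu$. On semi-local algebras the second functor is isomorphic to one of the first kind, by the construction in \cite[\S9]{Pa1}.
\end{proof}

\begin{thebibliography}{KMM}
\bibitem[Al]{Al} J. Alper, Adequate moduli spaces and geometrically reductive group schemes, Algebr. Geom. 1 (2014).
\bibitem[An]{An} J. Ansch\"utz, A Tannakian classification of torsors on the projective line, C. R. Math. 356 (2018).
\bibitem[\v Ce]{Ce} K. \v Cesnavi\v cius, Problems about torsors over regular rings, arXiv:2201.06424.
\bibitem[\v CF]{CF} K. \v Cesnavi\v cius, R. Fedorov, Unramified Grothendieck--Serre for isotropic groups, arXiv:2311.08660.
\bibitem[CJS]{CJS} V. Cossart, U. Jannsen, S. Saito, Desingularization: invariants and strategy, Lecture Notes in Math. 2270, 2020.
\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, Fibr\'es quadratiques et composantes connexes r\'eelles, Math. Ann. 244 (1979).
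\bibitem[FP]{FP} R. Fedorov, I. Panin, A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields, Publ. Math. IH\'ES 122 (2015).
\bibitem[Gi]{Gi} P. Gille, Torseurs sur la droite affine, Transform. Groups 7 (2002); erratum, 10 (2005).
\bibitem[GN]{GN} P. Gille, E. Neher, Group schemes over LG-rings and applications to cancellation theorems and Azumaya algebras, preprint, 2024.
\bibitem[Go]{Go} R. Goward, A simple algorithm for principalization of monomial ideals, Trans. Amer. Math. Soc. 357 (2005).
\bibitem[Gu]{Gu} N. Guo, Grothendieck--Serre for quasi-split groups over two-dimensional regular local rings, arXiv:2611.29864.
\bibitem[GL]{GL} N. Guo, F. Liu, Grothendieck--Serre for constant reductive group schemes, arXiv:2301.12460.
\bibitem[HHK]{HHK} D. Harbater, J. Hartmann, D. Krashen, Applications of patching to quadratic forms and central simple algebras, Invent. Math. 178 (2009).
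\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka, S. Mori, Rationally connected varieties, J. Algebraic Geom. 1 (1992).
\bibitem[Li]{Li} S. Li, Toroidal embedding of Chevalley groups over $\mathbb Z$, preprint, 2025.
\bibitem[Liu]{Liu} F. Liu, The unramified Grothendieck--Serre conjecture, arXiv:2609.20015.
\bibitem[ML]{ML} S. MacLane, A construction for absolute values in polynomial rings, Trans. Amer. Math. Soc. 40 (1936).
\bibitem[Na]{Na} A. Nath, Compactification of reductive group schemes, preprint, 2026.
\bibitem[Pa1]{Pa1} I. Panin, Two purity theorems and the Grothendieck--Serre's conjecture concerning principal $G$-bundles, arXiv:1707.01763.
\bibitem[Pa2]{Pa2} I. Panin, A short exact sequence, arXiv:2101.07244.
\bibitem[Pa3]{Pa3} I. Panin, Proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing a field, Izv. Math. 84 (2020).
\bibitem[PG]{PG} I. Panin, I. Gaidai-Turlov, Unramified case of Colliot-Th\'el\`ene conjecture on quadratic forms, arXiv:2611.10978.
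\bibitem[Qu]{Qu} D. Quillen, Projective modules over polynomial rings, Invent. Math. 36 (1976).
\bibitem[RG]{RG} M. Raynaud, L. Gruson, Crit\`eres de platitude et de projectivit\'e, Invent. Math. 13 (1971).
\bibitem[Su]{Su} H. Sumihiro, Equivariant completion II, J. Math. Kyoto Univ. 15 (1975).
\bibitem[Th]{Th} R. Thomason, Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes, Adv. Math. 65 (1987).
\bibitem[Tu]{Tu} A. Tursunbaev, The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic forms, arXiv:2612.04284.
\end{thebibliography}
\end{document}
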